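\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Quaternionic-K\"ahler manifolds]{A rigidity theorem for quaternionic-K\"ahler manifolds with negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Let $M$ be a compact quaternionic-K\"ahler manifold of dimension $4m$ with negative scalar curvature, where $2 \leq m \leq 7$. We prove that $M$ is a quotient of quaternionic hyperbolic space if and only if $\pi_1(M)$ acts isometrically, without a fixed point, on an $L^{4m+2}$-space. Consequently, every non-elementary hyperbolic quotient of $\pi_1(M)$ has conformal dimension at least $4m+2$, and equality holds only for the fundamental group of a quaternionic hyperbolic manifold. No assumption is made on the sectional curvature.
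\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact, connected quaternionic-K\"ahler manifold of dimension $4m \geq 8$ whose scalar curvature is negative. We write $I_1,I_2,I_3$ for a local frame of the quaternionic structure with $I_1I_2=I_3$, and we put $I_0=\text{\rm id}$. We scale the metric so that $\text{\rm Ric} = -4(m+2)g$. Alekseevskii's decomposition of the curvature tensor (see \cite{Besse}, Chapter 14) then reads $R=R_1-4R_0$, where
\begin{align*}
4R_0(X,Y,Z,W) &= g(X,Z)g(Y,W)-g(X,W)g(Y,Z) \\
&+ \sum_{a=1}^3 \big[ 2g(I_aX,Y)g(I_aZ,W)+g(I_aX,Z)g(I_aY,W) \\
&\hspace{20mm} -g(I_aX,W)g(I_aY,Z) \big].
\end{align*}
The tensor $R_0$ is parallel. The tensor $R_1$ is an algebraic curvature tensor with vanishing Ricci tensor, and $R_1(X,Y,I_aZ,I_aW)=R_1(X,Y,Z,W)$. It vanishes identically if and only if the universal cover $\tilde M$ is the quaternionic hyperbolic space $\mathbb{H}H^m$.

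We put $\Gamma=\pi_1(M)$. A group has \emph{property $FL^p$} if each of its actions by affine isometries on a real $L^p$-space has a fixed point \cite{BFGM}. For $p=2$, this is Kazhdan's property (T).

\begin{theorem}
\label{main.thm}
Let $(M,g)$ be a compact quaternionic-K\"ahler manifold of dimension $4m$ with negative scalar curvature, where $2 \leq m \leq 7$. Let $\Gamma_0$ be a normal subgroup of $\Gamma$, and let $1<p \leq 4m+2$. Then $\Gamma/\Gamma_0$ fails to have property $FL^p$ if and only if $p=4m+2$, $\Gamma_0=\{1\}$, and $R_1=0$.
\end{theorem}

Theorem \ref{main.thm} has a consequence for the Ahlfors regular conformal dimension of the boundary of a word-hyperbolic group.

\begin{corollary}
\label{conformal.dimension}
Let $(M,g)$ be as in Theorem \ref{main.thm}, and suppose that $\Gamma/\Gamma_0$ is a non-elementary word-hyperbolic group. Then its boundary has conformal dimension at least $4m+2$. Equality holds if and only if $\Gamma_0=\{1\}$ and $\tilde M$ is isometric to $\mathbb{H}H^m$.
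\end{corollary}

In higher dimensions, we obtain a range of exponents which falls short of $4m+2$ by less than four percent.

\begin{theorem}
\label{large.m}
Let $(M,g)$ be a compact quaternionic-K\"ahler manifold of dimension $4m \geq 32$ with negative scalar curvature. Then $\Gamma$ has property $FL^p$ whenever
\[1<p<p_m := \tfrac{1}{9} \Big( 22m-4+4\sqrt{10(m-1)(m+8)} \Big).\]
\end{theorem}

For positive scalar curvature, Brendle and Semmelmann \cite{BS} proved that nonnegative sectional curvature forces a quaternionic-K\"ahler manifold to be symmetric. The curvature assumption has since been removed by the solution of the LeBrun-Salamon conjecture \cite{OpenAI}, \cite{HLW} (see also \cite{Fu}). For negative scalar curvature, it is an open question whether every compact example is locally symmetric. We do not settle this question, and we do not know whether Theorem \ref{main.thm} holds for $m \geq 8$.

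The Hilbert space case goes back to Kostant \cite{Kostant} for lattices in $\text{\rm Sp}(m,1)$, and to the Bochner formula of Corlette \cite{Corlette}; related vanishing theorems appear in \cite{SW}. By an observation of Fisher and Margulis, property (T) implies property $FL^p$ for $p$ slightly larger than $2$ (see \cite{BFGM}). In the other direction, Pansu \cite{Pansu2} showed that cocompact lattices in $\text{\rm Sp}(m,1)$ do not have property $FL^p$ for $p>4m+2$ (see also \cite{CTV}). He also computed the conformal dimension of their boundaries \cite{Pansu1}. Earlier characterizations of $\mathbb{H}H^m$ among quaternionic-K\"ahler manifolds, due to Kong, Li, and Zhou \cite{KLZ} and Ledrappier and Wang \cite{LW}, involve the bottom of the spectrum or the volume entropy of $g$. The hypotheses above involve only the fundamental group.

The strategy of deducing a fixed point property from a Bochner formula follows Mok \cite{Mok} and Korevaar and Schoen \cite{KS}; Bourdon \cite{Bourdon} used the $p$-Laplacian for this purpose on simplicial complexes. Our argument rests on three divergence identities for $p$-harmonic functions in which $R_1$ does not appear, and on the equality case of a suitable linear combination of them.

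\section{Proof of Theorem \ref{main.thm}}

We allow arbitrary $m \geq 2$ unless stated otherwise. Our sign convention is that $R(X,Y,X,Y)$ is the sectional curvature, so that $\langle D^2_{X,Y}Z-D^2_{Y,X}Z,W \rangle=-R(X,Y,Z,W)$.

\begin{lemma}
\label{traces}
Let $\nu$ be a unit vector, let $X$ be a unit vector orthogonal to $I_0\nu,\hdots,I_3\nu$, and let $\{f_i\}$ be an orthonormal basis of the tangent space. Then
\[\sum_{a=1}^3 R(\nu,I_a\nu,\nu,I_a\nu)=-12, \qquad \sum_{a=0}^3 R(\nu,I_aX,\nu,I_aX)=-4,\]
and $\sum_i R(I_a\nu,f_i,\nu,I_af_i)=4m$ for $a \in \{1,2,3\}$.
\end{lemma}

\textbf{Proof.}
Lemma 4 in \cite{BS}, which is a purely algebraic consequence of the first Bianchi identity, states that $\sum_{a=0}^3 R_1(Y,I_aV,W,I_aV)=0$ for all $V,Y,W$. So $R_1$ does not contribute to the first two sums. It does not contribute to the third, because $R_1(I_a\nu,f_i,\nu,I_af_i)=-R_1(I_a\nu,f_i,I_a\nu,f_i)$ and $R_1$ has vanishing Ricci tensor. For $R_0$, the three sums equal $3$, $1$, and $-m$. \\

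Let $p>2$. Let $u$ be a smooth solution of $\dv(|\nabla u|^{p-2}\nabla u)=0$ on an open subset of $\tilde M$ on which $\varphi=|\nabla u|$ is positive. We put
\[\nu=\varphi^{-1}\nabla u, \qquad e_a=I_a\nu, \qquad B=\varphi^{-1}D^2u,\]
so that $\nabla \log \varphi=B\nu$. Let $L$ be the span of $\nu,e_1,e_2,e_3$, and let $P$ be the orthogonal projection onto $L^\perp$. For $a,b \in \{1,2,3\}$, we define
\[x=B(\nu,\nu), \qquad \beta_a=B(\nu,e_a), \qquad C_{ab}=B(e_a,e_b), \qquad t=\tr C,\]
\[w=PB\nu, \qquad c_a=-I_aPBe_a, \qquad c=c_1+c_2+c_3.\]
We write the restriction of the bilinear form $B$ to $L^\perp$ as $B^++B^-$, where $B^+$ is the average of $B(I_a \cdot,I_a \cdot)$ over $a \in \{0,1,2,3\}$. This decomposition is orthogonal, and $B^-$ is trace-free. With $y=\tr B^+$, the equation for $u$ becomes
\begin{equation}
\label{equation}
t+y=-(p-1)x.
\end{equation}
The vector fields
\[V_0=(t+y)\nu-\sum_a \beta_ae_a-w, \qquad V_1=t\nu-\sum_a \beta_ae_a, \qquad V_2=c\]
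do not depend on the frame $I_1,I_2,I_3$. They are unchanged if $u$ is multiplied by a nonzero real constant. We define
\[\mathscr{D}_j=\varphi^{-p}\dv(\varphi^pV_j)=\dv V_j+p \, \langle B\nu,V_j \rangle.\]

\begin{lemma}
\label{identities}
We have
\begin{align*}
\mathscr{D}_0 &= 4(m+2)-(p-1)x^2-p|\beta|^2-p|w|^2-|C|^2 \\
&\quad -2\sum_a |c_a|^2-|B^+|^2-|B^-|^2, \\
\mathscr{D}_1 &= 12+xt-p|\beta|^2-|C|^2-\sum_a |c_a|^2+3\langle w,c \rangle, \\
\mathscr{D}_2 &= 12(m-1)-ty+(p-1)\langle w,c \rangle+2|c|^2-\sum_a |c_a|^2+3|B^+|^2-|B^-|^2.
\end{align*}
\end{lemma}

\textbf{Proof.}
Let $AX=D_X\nu=BX-B(X,\nu)\nu$. Then
\[A\nu=\sum_a \beta_ae_a+w, \qquad Ae_a=\sum_b C_{ab}e_b+I_ac_a,\]
$\tr A=t+y$, and $\tr(I_aA)=-\beta_a$. We compute at a point where $DI_a=0$. At this point, $D_Xe_a=I_aAX$.

\textit{Step 1.} Since $V_0=(\dv \nu)\nu-D_\nu\nu$, we have
\begin{align*}
\dv V_0 &= (\tr A)^2-\tr(A^2)-\text{\rm Ric}(\nu,\nu) \\
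&= (t+y)^2-|C|^2-2\sum_a|c_a|^2-|B^+|^2-|B^-|^2+4(m+2).
\end{align*}
By (\ref{equation}),
\begin{equation}
\label{sign}
\langle B\nu,V_0 \rangle=-(p-1)x^2-|\beta|^2-|w|^2.
\end{equation}
This gives the formula for $\mathscr{D}_0$.

\textit{Step 2.} We write $V_1=\sum_a (\langle Ae_a,e_a \rangle \nu-\langle A\nu,e_a \rangle e_a)$. The terms in $\dv V_1$ which involve $DA$ add up to
\[\sum_a \langle D^2_{\nu,e_a}\nu-D^2_{e_a,\nu}\nu,e_a \rangle=12\]
by Lemma \ref{traces}. The remaining terms are
\begin{align*}
t \tr A+\sum_a \big[ &\langle AI_aA\nu,e_a \rangle+\langle Ae_a,I_aA\nu \rangle-\beta_a\tr(I_aA) \\
&-\langle A^2e_a,e_a \rangle-\langle A\nu,I_aAe_a \rangle \big].
\end{align*}
As $C$ is symmetric, the five terms in the bracket, with their signs, sum over $a$ to
\[\langle w,c \rangle-|\beta|^2, \quad \langle w,c \rangle, \quad |\beta|^2, \quad -|C|^2-\sum_a|c_a|^2, \quad \langle w,c \rangle,\]
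respectively. Therefore,
\begin{equation}
\label{div.V1}
\dv V_1=12+t(t+y)+3\langle w,c \rangle-|C|^2-\sum_a|c_a|^2.
\end{equation}
The formula for $\mathscr{D}_1$ follows from (\ref{equation}) and $\langle B\nu,V_1 \rangle=xt-|\beta|^2$.

\textit{Step 3.} We have $V_1+V_2=\sum_a (\tr(I_aA)e_a-I_aAe_a)$. The terms in its divergence which involve $DA$ add up to $\sum_{a,i} R(e_a,f_i,\nu,I_af_i)=12m$. Hence,
\begin{equation}
\label{div.sum}
\dv(V_1+V_2)=12m+|\beta|^2-\sum_a \tr(I_aAI_aA).
\end{equation}
Choose the basis $\{f_i\}$ so that it contains $\nu,e_1,e_2,e_3$, and write
\[\tr(I_aAI_aA)=\sum_{i,j} \langle Af_i,I_af_j \rangle \, \langle Af_j,I_af_i \rangle.\]
We split this sum into three parts.

The terms with $f_i,f_j \in L^\perp$ contribute $|B^-|^2-3|B^+|^2$ after summation over $a$.

For $a=1$, the terms with exactly one of $f_i,f_j$ in $L$ contribute $-2\langle w,c_1 \rangle-4\langle c_2,c_3 \rangle$. The cyclic sum of this expression is $-2\langle w,c \rangle-2|c|^2+2\sum_a|c_a|^2$.

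For $a=1$, the terms with $f_i,f_j \in L$ contribute
\[\beta_1^2+2\beta_3C_{12}-2\beta_2C_{13}+2C_{23}^2-2C_{22}C_{33}.\]
The cyclic sum of this expression is $|\beta|^2+|C|^2-t^2$.

We insert these three contributions into (\ref{div.sum}) and subtract (\ref{div.V1}). The result is
\[\dv V_2=12(m-1)-ty-\langle w,c \rangle+2|c|^2-\sum_a|c_a|^2+3|B^+|^2-|B^-|^2.\]
Since $\langle B\nu,V_2 \rangle=\langle w,c \rangle$, Lemma \ref{identities} is proved. \\

Given $s \geq 1$, we put
\[\rho=m-1-\frac{(m+2)s}{3}, \qquad \theta=\frac{2s+\rho+5}{3}, \qquad q=\frac{1}{p-1}.\]
The number $\rho$ is chosen so that the constant terms in $\mathscr{D}_2-s\mathscr{D}_0-\rho\mathscr{D}_1$ cancel. Let $C^\circ$ and $B^\circ$ be the trace-free parts of $C$ and $B^+$. Lemma \ref{identities} and (\ref{equation}) give
\begin{align}
\label{combination}
\mathscr{D}_2-s\mathscr{D}_0-\rho\mathscr{D}_1 &= (s-1)|B^-|^2+(s+3)|B^\circ|^2+(s+\rho)(|C^\circ|^2+p|\beta|^2) \notag \\
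&+(2s+\rho-1)\sum_a \Big|c_a-\frac{c}{3}\Big|^2+\Phi_1(t,y)+\Phi_2(w,c),
\end{align}
where
\begin{align*}
\Phi_1(t,y) &= (s+\rho)\Big(\frac{1}{3}+q\Big)t^2-\big(1-(2s+\rho)q\big)ty+\Big(\frac{s+3}{4m-4}+sq\Big)y^2, \\
\Phi_2(w,c) &= sp|w|^2+(p-1-3\rho)\langle w,c \rangle+\theta|c|^2.
\end{align*}
Note that $\Phi_1$ is positive definite if
\begin{equation}
\label{criterion}
\frac{(s+\rho)(s+3)}{3(m-1)}>\frac{25}{36} \qquad \text{and} \qquad \frac{1}{6} \leq (2s+\rho)q \leq 1.
\end{equation}

\begin{lemma}
\label{positivity}
Suppose that $2 \leq m \leq 7$ and $s=\frac{3(m+4)}{5m-2}$. Then $s \geq 1$, $s+\rho>0$, and $2s+\rho>1$. If $p=4m+2$, then $\Phi_1$ is positive definite and $\Phi_2=\theta|c+3w|^2$. If $p=4m+2-\varepsilon$ and $\varepsilon>0$ is sufficiently small, then $\Phi_1$ and $\Phi_2$ are both positive definite.
\end{lemma}

\textbf{Proof.}
We have $1 \leq s \leq \frac{9}{4}$ and
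\[s+\rho=\frac{2(m-1)(2m-3)}{5m-2}, \qquad 2s+\rho=\frac{4m^2-7m+18}{5m-2}>1.\]
Moreover,
\[\theta=\frac{2(2m+1)(m+4)}{3(5m-2)}, \qquad s(4m+2)=9\theta, \qquad 4m+1-3\rho=6\theta.\]
For $p=4m+2-\varepsilon$, it follows that
\[\Phi_2=\theta|c+3w|^2-\varepsilon\langle w,c+3w \rangle+\varepsilon(3-s)|w|^2.\]
This proves the statements about $\Phi_2$.

By continuity, it suffices to consider $\Phi_1$ for $p=4m+2$. If $m=2$, then $\Phi_1=\frac{1}{9}t^2-\frac{13}{18}ty+\frac{25}{16}y^2$, which is positive definite. If $m \geq 3$, we verify (\ref{criterion}). We have
\[\frac{(s+\rho)(s+3)}{3(m-1)}=\frac{4(2m-3)(3m+1)}{(5m-2)^2}>\frac{25}{36},\]
because $239m^2-508m-532>0$. Furthermore,
\[(2s+\rho)q=\frac{4m^2-7m+18}{(5m-2)(4m+1)}.\]
This number is at most $1$, and it is at least $\frac{1}{6}$ because $4m^2-39m+110>0$. Lemma \ref{positivity} is proved. \\

In order to integrate (\ref{combination}), we must deal with critical points. A weak solution $u \in W^{1,p}_{\text{\rm loc}}(\tilde M)$ of the $p$-Laplace equation is of class $C^1$ by \cite{DiBenedetto}, \cite{Tolksdorf}, and it is smooth on $\{\varphi>0\}$. We extend $B$, $V_j$, and $\mathscr{D}_j$ by zero to the set $\{\varphi=0\}$.

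\begin{lemma}
\label{critical.set}
Let $p>2$, and let $u$ be a weak solution of the $p$-Laplace equation on $\tilde M$. For each $\eta \in C_c^\infty(\tilde M)$, we have
\[\int \eta^2\varphi^p|B|^2 \leq K \int (\eta^2+|\nabla\eta|^2)\varphi^p,\]
where $K$ depends only on $m$ and $p$. Moreover, $\dv(\varphi^pV_j)=\varphi^p\mathscr{D}_j$ on $\tilde M$ in the sense of distributions.
\end{lemma}

\textbf{Proof.}
Fix a smooth nondecreasing function $\psi$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put $\psi_\delta=\psi(\varphi/\delta)$. On $\{\varphi>0\}$, we have $\mathscr{D}_0 \leq 4(m+2)-|B|^2$. We multiply by $\eta^2\psi_\delta\varphi^p$ and integrate by parts. By (\ref{sign}), $\langle \nabla\psi_\delta,V_0 \rangle \leq 0$. Hence,
\[\int \eta^2\psi_\delta\varphi^p|B|^2 \leq 4(m+2)\int \eta^2\varphi^p+2\int \eta\psi_\delta\varphi^p\langle \nabla\eta,V_0 \rangle.\]
Since $|V_j| \leq K|B|$, the first assertion follows from Young's inequality upon sending $\delta \to 0$.

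In particular, $\varphi^pV_j$ and $\varphi^p\mathscr{D}_j$ are locally integrable. The function $\dv(\psi_\delta\varphi^pV_j)-\psi_\delta\varphi^p\mathscr{D}_j$ is bounded by a constant multiple of $\varphi^p|B|^2$, and it vanishes outside $\{\delta \leq \varphi \leq 2\delta\}$. So it converges to $0$ in $L^1_{\text{\rm loc}}$ as $\delta \to 0$. This gives the second assertion. \\

We next turn to group actions. Put $\Lambda=\Gamma/\Gamma_0$, and let $S$ be a finite symmetric generating set of $\Gamma$. For an isometric action of $\Lambda$, we write $d(v)=\max_{\gamma \in S}\|\gamma \cdot v-v\|$. The following rescaling argument is standard (cf. \cite{KS}, \cite{BFGM}).

\begin{lemma}
\label{limit.action}
Suppose that $p_k \to p \in (2,\infty)$, and that $\Lambda$ fails to have property $FL^{p_k}$ for each $k$. Then $\Lambda$ acts by affine isometries on $L^p(\Omega)$, for some standard probability space $\Omega$, in such a way that $d(v) \geq \frac{1}{2}$ for all $v$.
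\end{lemma}

\textbf{Proof.}
For each $k$, take an action on an $L^{p_k}$-space without a fixed point. There is a point $v_k$ such that $d(v) \geq \frac{1}{2}d(v_k)$ whenever $\|v-v_k\| \leq k \, d(v_k)$. Otherwise, iteration would produce a Cauchy sequence converging to a fixed point. We translate and rescale so that $v_k=0$ and $d(v_k)=1$. Then $\Lambda$ acts by affine isometries on the ultraproduct of these Banach lattices, and $d \geq \frac{1}{2}$ there.

Disjoint elements of the ultraproduct have disjoint representatives, so they satisfy $\|v+v'\|^p=\|v\|^p+\|v'\|^p$. Consider the smallest closed sublattice which contains the orbit of $0$ and is invariant under the linear part of the action. It is separable and invariant under the action. By Kakutani's representation theorem (\cite{LT}, Theorem 1.b.2), it is isometric to $L^p(\Omega)$ for a standard probability space $\Omega$. \\

Fix a nonnegative function $\chi \in C_c^\infty(\tilde M)$ such that $\sum_{\gamma \in \Gamma} \chi \circ \gamma=1$.

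\begin{proposition}
\label{family}
Suppose that $p>2$ and that $\Lambda$ does not have property $FL^p$. Then there are a probability space $\Omega$ and weak solutions $u_\omega$, $\omega \in \Omega$, of the $p$-Laplace equation on $\tilde M$ with the following properties:
\begin{itemize}
\item[(i)] The function $u_\omega$ is nonconstant for a set of $\omega$ of positive measure.
\item[(ii)] For almost every $\omega$, the form $du_\omega$ is invariant under $\Gamma_0$.
\item[(iii)] For each $\gamma \in \Gamma$ and each $j \in \{0,1,2\}$, we have
\[\int_\Omega \int_{\tilde M} (\chi \circ \gamma) \, \varphi^p\mathscr{D}_j=0,\]
and this integral converges absolutely.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Take the action given by Lemma \ref{limit.action} with $p_k=p$, and view it as an action of $\Gamma$. Since $p \neq 2$, the Banach-Lamperti theorem \cite{Lamperti} shows that its linear part has the form
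\[(T_\gamma f)(\omega)=k_\gamma(\omega) \, f(\sigma_\gamma\omega).\]
Here, $\sigma_\gamma$ is an invertible nonsingular transformation of $\Omega$, and $|k_\gamma|^p$ is its Radon-Nikodym derivative.

Let $\mathscr{L}$ be the space of measurable families $\alpha=(\alpha_\omega)$ of one-forms on $\tilde M$ such that
\begin{equation}
\label{equivariance}
\gamma^*\alpha_\omega=k_\gamma(\omega) \, \alpha_{\sigma_\gamma\omega} \qquad \text{for all $\gamma \in \Gamma$}
\end{equation}
and $\|\alpha\|^p=\int_\Omega\int_{\tilde M}\chi|\alpha|^p<\infty$. This is a reflexive Banach space. Consider the maps $U: \tilde M \to L^p(\Omega)$ obtained by adding to the map $z \mapsto \sum_\gamma \chi(\gamma^{-1}z) \, (\gamma \cdot 0)$ a finite number of maps of the form
\begin{equation}
\label{variation}
z \mapsto \sum_\gamma \zeta(\gamma^{-1}z) \, T_\gamma f, \qquad \zeta \in C_c^\infty(\tilde M), \quad f \in L^p(\Omega).
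\end{equation}
Each such map is equivariant, and the differentials $dU$ form an affine subspace of $\mathscr{L}$. Let $\alpha$ be an element of least norm in the closure of this subspace.

We claim that $\alpha \neq 0$. Fix a ball $E \subset \tilde M$, and let $v$ be the average of $U$ over $E$. Then $\gamma \cdot v$ is the average of $U$ over $\gamma E$. For each $\omega$, we apply the Poincar\'e inequality on a bounded connected smooth domain containing $E$ and all the balls $\gamma E$ with $\gamma \in S$. Integrating over $\Omega$ gives $\frac{1}{2} \leq d(v) \leq K\|dU\|$, with $K$ independent of $U$. The claim follows.

For almost every $\omega$, the form $\alpha_\omega$ is closed, being a limit of closed forms in $L^p_{\text{\rm loc}}$. So $\alpha_\omega=du_\omega$ for some $u_\omega \in W^{1,p}_{\text{\rm loc}}(\tilde M)$. We vary $\alpha$ by the differential of (\ref{variation}) and unfold the sum over $\gamma$ by means of (\ref{equivariance}). This yields
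\[\int_\Omega f \int_{\tilde M} |\alpha|^{p-2}\langle \alpha,d\zeta \rangle=0\]
for all $f$ and $\zeta$. Letting $\zeta$ run through a countable dense set, we see that almost every $u_\omega$ is a weak solution of the $p$-Laplace equation. This proves (i). Statement (ii) follows from (\ref{equivariance}), since $T_\gamma$ is the identity for $\gamma \in \Gamma_0$.

By Lemma \ref{critical.set}, $\varphi^pV_j$ and $\varphi^p\mathscr{D}_j$ are integrable over the product of $\Omega$ with any compact subset of $\tilde M$. Recall that $V_j$ is unchanged when $u$ is multiplied by a nonzero constant. Therefore, (\ref{equivariance}) implies that the vector field $\int_\Omega \varphi^pV_j$ is invariant under $\Gamma$. It descends to an integrable vector field on $M$ whose distributional divergence is $\int_\Omega \varphi^p\mathscr{D}_j$. As $M$ is compact, (iii) follows. \\

\begin{proposition}
\label{subcritical}
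Suppose that $p>2$, $s \geq 1$, $s+\rho>0$, and $2s+\rho>1$. If $\Phi_1$ and $\Phi_2$ are positive definite, then $\Gamma$ has property $FL^r$ for all $r \in (1,p]$.
\end{proposition}

\textbf{Proof.}
Assume that $\Gamma$ does not have property $FL^p$, and consider the functions $u_\omega$ from Proposition \ref{family}. Every term on the right hand side of (\ref{combination}) is nonnegative. By (iii), all these terms vanish on $\{\varphi>0\}$ for almost every $\omega$. Thus, $t$, $y$, $\beta$, $C$, $w$, and $c_a$ vanish on this open set. In particular, $V_1=0$ there, and so $\mathscr{D}_1=0$. But Lemma \ref{identities} gives $\mathscr{D}_1=12$. So $\{\varphi>0\}$ is empty for almost every $\omega$, contrary to (i). Hence, $\Gamma$ has property $FL^p$.

Marrakchi and de la Salle \cite{MdlS} proved that a group with an unbounded affine isometric action on an $L^r$-space has such an action on an $L^p$-space for every $p \geq r$. For $1<r<\infty$, an action with bounded orbits has a fixed point. The assertion follows. \\

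Lemma \ref{positivity} and Proposition \ref{subcritical} show that $\Gamma$, and hence $\Lambda$, has property $FL^p$ for $2 \leq m \leq 7$ and $1<p<4m+2$. It remains to study the exponent $p=4m+2$.

\begin{proposition}
\label{critical}
Suppose that $2 \leq m \leq 7$ and that $\Lambda$ does not have property $FL^{4m+2}$. Then there is a smooth function $f: \tilde M \to \mathbb{R}$ which is invariant under $\Gamma_0$ and satisfies $|\nabla f|=1$ and $\Delta f=4m+2$.
\end{proposition}

\textbf{Proof.}
Put $p=4m+2$, choose $s$ as in Lemma \ref{positivity}, and consider the functions $u_\omega$ from Proposition \ref{family}. As before, all terms on the right hand side of (\ref{combination}) vanish on $\{\varphi>0\}$ for almost every $\omega$. In view of Lemma \ref{positivity} and (\ref{equation}), this means that
\[x=t=y=0, \quad \beta=0, \quad C=0, \quad B^+=0, \quad c_1=c_2=c_3=-w.\]
Consequently, $V_0=-w$, $V_1=0$, and $w=\nabla\log\varphi$. Lemma \ref{identities} now gives
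\[0=\mathscr{D}_1=12-12|w|^2,\]
so $|w|=1$. Using Lemma \ref{identities} again, we obtain
\[\mathscr{D}_0=4(m+2)-p-6-|B^-|^2=-|B^-|^2.\]
By Proposition \ref{family}(iii), $\mathscr{D}_0=0$ for almost every $\omega$.

We may therefore fix $\omega$ so that $u_\omega$ is nonconstant, $du_\omega$ is invariant under $\Gamma_0$, and the identities
\[|\nabla\log\varphi|=1, \qquad \dv(\varphi^p \, \nabla\log\varphi)=0\]
hold on $\{\varphi>0\}$. By the first identity, the continuous function $\varphi$ cannot decrease to zero along a path of finite length. So $\varphi>0$ on all of $\tilde M$, and $f=-\log\varphi$ has the required properties. \\

The next lemma is a version of the rigidity argument for Busemann functions in \cite{KLZ} and \cite{LW}. We include the proof.

\begin{lemma}
\label{rigidity}
Let $f$ be a function as in Proposition \ref{critical}. Then $R_1=0$ and $\Gamma_0=\{1\}$.
\end{lemma}

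\textbf{Proof.}
Let $N=\nabla f$ and $H=D^2f$. The integral curves of $N$ are complete geodesics, and $HN=0$. Along such a geodesic,
\[H'+H^2+R(\cdot,N,\cdot,N)=0.\]
We choose $I_1,I_2,I_3$ to be parallel along the geodesic. We decompose $N^\perp$ orthogonally into the span of $I_1N,I_2N,I_3N$ and $m-1$ parallel quaternionic lines. Let $h_0,h_1,\hdots,h_{m-1}$ be the traces of $H$ over these subspaces. Lemma \ref{traces} and the Cauchy-Schwarz inequality give
\[h_0' \leq 12-\tfrac{1}{3}h_0^2, \qquad h_l' \leq 4-\tfrac{1}{4}h_l^2 \quad (1 \leq l \leq m-1).\]
Since these functions do not blow up in finite backward time, we must have $h_0 \leq 6$ and $h_l \leq 4$. Their sum is $\Delta f=4m+2$. So $h_0=6$ and $h_l=4$ identically, and equality holds in the Cauchy-Schwarz inequality. This shows that
\begin{equation}
\label{hessian}
D_XN=X-g(X,N)N+\sum_{a=1}^3 g(X,I_aN)I_aN.
\end{equation}

The tensor $\sum_a I_a \otimes I_a$ is parallel. Differentiating (\ref{hessian}) therefore expresses $R(X,Y,N,\cdot)$ by a universal formula in $X$, $Y$, $N$, $g$, and the $I_a$. The gradient of a Busemann function on $\mathbb{H}H^m$ also satisfies (\ref{hessian}), so this formula must agree with $-4R_0(X,Y,N,\cdot)$. Thus, $R_1$ vanishes whenever one of its arguments is $N$. The same then holds for $I_aN$. By the second Bianchi identity and (\ref{hessian}),
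\begin{align*}
(D_NR_1)(X,Y,Z,W) &= -R_1(D_XN,Y,Z,W)-R_1(X,D_YN,Z,W) \\
&= -2R_1(X,Y,Z,W).
\end{align*}
So $|R_1|$ grows exponentially along the backward flow of $N$ unless it vanishes. As $M$ is compact, we conclude that $R_1=0$.

Finally, suppose that $\Gamma_0$ contains an element $\gamma \neq 1$. Since $M$ is compact, $\gamma$ translates some unit speed geodesic $\ell$ in $\tilde M$. The function $f \circ \ell$ is periodic, and it is convex by (\ref{hessian}). So it is constant, and $\ell'$ is orthogonal to $N$. But then (\ref{hessian}) gives $(f \circ \ell)'' \geq 1$, a contradiction. Lemma \ref{rigidity} is proved. \\

This establishes the ``only if'' part of Theorem \ref{main.thm}. For the converse, we use the following theorem of Bourdon and Pajot \cite{BP}: if $\Lambda$ is a non-elementary word-hyperbolic group and $p$ exceeds the conformal dimension of its boundary, then $H^1(\Lambda,\ell^p(\Lambda)) \neq 0$. In particular, such a group does not have property $FL^p$.

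If $R_1=0$, then $\Gamma$ is a non-elementary word-hyperbolic group. The Carnot metric on its boundary is Ahlfors regular of dimension $4m+2$. So $\Gamma$ does not have property $FL^p$ for any $p>4m+2$. By Lemma \ref{limit.action}, it does not have property $FL^{4m+2}$ either. Theorem \ref{main.thm} is proved.

\section{Proof of Corollary \ref{conformal.dimension}}

Suppose that the boundary of $\Lambda=\Gamma/\Gamma_0$ has conformal dimension at most $4m+2$. By the theorem of Bourdon and Pajot, $\Lambda$ does not have property $FL^p$ for any $p>4m+2$. Lemma \ref{limit.action} shows that it does not have property $FL^{4m+2}$. By Theorem \ref{main.thm}, $\Gamma_0=\{1\}$ and $\tilde M$ is isometric to $\mathbb{H}H^m$. In this case, the conformal dimension equals $4m+2$ (see \cite{Pansu1}). This gives both the inequality and the characterization of equality.

\section{Proof of Theorem \ref{large.m}}

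Let $m \geq 8$. We take $s=1$, so that
\[s+\rho=\frac{2(m-1)}{3}, \qquad 2s+\rho=\frac{2m+1}{3}, \qquad \theta=\frac{2(m+8)}{9}.\]
The form $\Phi_2$ is positive definite if and only if the quadratic polynomial
\[F(p)=9(p+4-2m)^2-8(m+8)p\]
is negative. The roots of $F$ are distinct, and the larger one is $p_m$. Since $F(4m+2)=4(m-7)^2>0$ and $F'(4m+2)>0$, we have $p_m<4m+2$. The inequality $(m-1)(m+8) \geq (m+2)^2$ gives $p_m>\frac{24}{25}(4m+2)$.

If $p<p_m$ is sufficiently close to $p_m$, then $\Phi_2$ is positive definite. Moreover,
\[\frac{(s+\rho)(s+3)}{3(m-1)}=\frac{8}{9}, \qquad \frac{1}{6}<\frac{2m+1}{3(p-1)}<1.\]
So (\ref{criterion}) holds, and $\Phi_1$ is positive definite as well. Theorem \ref{large.m} now follows from Proposition \ref{subcritical}.

\end{document}
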